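# AN EFFECTIVE CRITERION AND AN INVARIANCE PRINCIPLE FOR RANDOM WALKS ON RANDOM WALKS IN DIMENSION THREE AND HIGHER

Claude

*Autonomous unpublished manuscript*

We study a random walk on $\mathbb Z^d$, $d\ge3$, whose jump probabilities depend on the local state of a Poisson system of independent random walks. In more than one dimension, the known limit theorems for this model require a high density of particles and a drift. We remove both requirements. At every density, and for every local jump rule satisfying a weak ellipticity condition, we prove a strong law of large numbers and show that ballistic behavior is equivalent to an effective condition on the mean displacement at one finite time. We then prove a functional central limit theorem for almost every initial configuration of the particles. The limit is nondegenerate when the jump rule is uniformly elliptic. The results include the case of vanishing velocity.

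**1. Introduction.** Random walks in dynamic random environment are well understood when the environment forgets its initial state uniformly; see [1, 15], and [2] for weaker mixing conditions. Conservative particle systems do not behave in this way. A fluctuation of the density on a region of diameter $L$ survives for a time of order $L^2$, and the walk may keep meeting the same particles. One of the basic examples is the "random walk on random walks" of [9], in which the environment is a Poisson system of independent particles.

In one dimension, the high density regime was treated in [9]. A law of large numbers for all but at most two densities, and a central limit theorem when the speed is nonzero, were obtained in [10]; see [4, 5] for later developments. These nonperturbative results rely on the order of the line. In higher dimensions, den Hollander, Kesten and Sidoravicius [6] studied the speed as the density tends to infinity. The work closest to ours is that of Blondel, Hilário, dos Santos, Sidoravicius and Teixeira [3]. They prove a law of large numbers and a central limit theorem at high density, under a drift condition which lets the walk escape from the particles it has met and so produces regeneration times. To our knowledge, both limit theorems have remained open at general density in every dimension $d\ge2$. We establish them here when $d\geq3$.

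We begin with the model. Let $q$ be a probability on $\mathbb Z^d$ and let $p_t$ be its $t$-fold convolution. We assume that

$$\sup_x p_t(x)\le \bar K t^{-3/2}\qquad\text{for } t\ge1. \tag{1.1}$$

The dimension enters only through (1.1). When $d\ge3$, this bound holds for simple random walk, whether lazy, biased, or run in continuous time and observed at integer times. Particles move independently with step distribution $q$, and $\eta_t(x)$ is the number of particles at $x$ at time $t\in\mathbb N$. The product $\nu$ of Poisson laws with mean $\rho>0$ is invariant. We only consider configurations with $\sum_x\eta(x)p_t(y-x)<\infty$ for all $t,y$. They form a set of full measure which the dynamics preserves.

Fix two finite sets $W,\mathcal S\subset\mathbb Z^d$, the window and the set of steps. For each $a\in\mathbb N^W$, let $\pi(a,\cdot)$ be a probability on $\mathcal S$. We write $(\tau_x\eta)(y)=\eta(x+y)$ and $\omega_t=\tau_{X_t}\eta_t$. Given the particle trajectories, the walk $X$ is the Markov chain started at $0$ for which

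$$X_{t+1}-X_t=z\quad\text{with probability }\ \pi(\omega_t|_W,z). \tag{1.2}$$

Our only assumption on $\pi$ is that, for some $\kappa\in(0,1)$,

$$\mathcal S_0\overset{\rm def}=\{z\in\mathcal S:\ \pi(a,z)\ge\kappa\text{ for all }a\}\ne\emptyset. \tag{1.3}$$

We denote by $P_\eta$ the joint law of the particles and the walk when $\eta_0=\eta$, and we set $P=\int\nu(d\eta)P_\eta$. The $\sigma$-field $\mathcal F_t$ is generated by the particles and the walk up to time $t$. Given $\mathcal F_t$, the later steps are distributed as under $P_{\omega_t}$. Since $X_t$ takes at most $c(1+t)^d$ values and each $\tau_x\eta_t$ has law $\nu$,

$$P[\omega_t\in B]\le c(1+t)^d\,\nu(B)\qquad\text{for every measurable }B. \tag{1.4}$$

Our first result, Theorem 3.3, states that $X_n/n$ converges almost surely to a deterministic vector $v$, which is continuous in $\rho$. Moreover, for any unit vector $u$,

$$u\cdot v>0\quad\Longleftrightarrow\quad u\cdot E[X_n]>c_2n^{2/5}\ \text{ for some } n\ge1. \tag{1.5}$$

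For each $n$, the inequality on the right involves only a finite space-time box. Our second result, Theorem 4.1, states that for $\nu$-almost every $\eta$,

$$\Big(\frac{X_{\lfloor nt\rfloor}-ntv}{\sqrt n}\Big)_{t\ge0}\ \text{ converges in law under $P_\eta$ to a Brownian motion.} \tag{1.6}$$

The covariance is deterministic, and it is nondegenerate if $\mathcal S_0$ is not contained in an affine hyperplane. No drift, symmetry, monotonicity or smallness is assumed. We do not treat nearest-neighbor particles in $d=2$, nor the rules violating (1.3) that are allowed in [3].

Two steps of the proof have analogues in Goergen's work [7] on diffusions in static environments, which builds on Sznitman [16, 17]. There, ballistic behavior is reduced to a finite box by an induction in which moments on one scale control those on the next. The input for the induction is checked by applying the kernel of an unperturbed motion to the random field. The centered part of the field is then negligible, by a concentration inequality and the square summability of the kernel.

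We also use an induction on scales and a concentration estimate. The rate at which the walk meets new particles at time $s$ is a killed heat kernel applied to the initial configuration, and its squared fluctuation is of order $s^{-3/2}$. The new difficulty is that our environment has no finite range of dependence, and the errors $s^{-3/4}$ themselves are not summable. We therefore compare the laws of everything the walk observes in Hellinger distance, where only the squared errors add up. This use of square summability goes back to Kakutani [13]; see [12] for chains with long memory. Even from the worst starting point within polynomial range, the comparison costs only a factor $\exp(-c(\log n)^{2/3})$. The walk can therefore afford to try many times, and this takes the place of regeneration.

In Section 2 we prove that the walk loses its memory at a polynomial rate. Section 3 contains the induction on scales and the criterion (1.5). Section 4 is devoted to the invariance principle. Two elementary lemmas are proved in the Appendix.

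*Convention on constants.* Constants depend only on $d,\bar K,\kappa,W,\mathcal S$ and an upper bound $\bar\rho$ for $\rho$, unless further parameters are displayed. The value of $c$ may vary, while numbered constants are fixed. We write $\|\cdot\|_p$ for the norm of $L^p(P)$.

**2. Loss of memory.** The aim of this section is Proposition 2.3. For probabilities $\mu,\mu'$ on a countable set, let $\|\mu-\mu'\|=\sup_B|\mu(B)-\mu'(B)|$, and define the Hellinger distance $H$ by $H^2=1-\sum\sqrt{\mu\mu'}$. We recall that $H$ is a metric, that $H^2$ is jointly convex, and that

$$H^2\le\|\mu-\mu'\|\le\sqrt2\,H,\qquad \sum\min(\mu,\mu')\ge\tfrac12(1-H^2)^2. \tag{2.1}$$

Fix $z_0\in\mathcal S_0$, a number $A\ge1$ and a large integer $n$. With $c_1=c_1(A)\ge1$ chosen in Lemma 2.1 below, we set

$$b_s=c_1s^{-3/2}\log n,\qquad m=\lceil(8c_1\log n)^{2/3}\rceil. \tag{2.2}$$

Then

$$b_s\le\tfrac18\ \text{ for } s\ge m,\qquad \sum_{s\ge m}b_s\le\tfrac38m. \tag{2.3}$$

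Let $P^\flat_\eta$ be the law of the system in which the first $m$ steps of the walk are forced to equal $z_0$, after which (1.2) applies. We write $P^\flat=\int\nu(d\eta)P^\flat_\eta$. By (1.3),

$$w_\eta\overset{\rm def}=dP^\flat_\eta/dP_\eta\ \text{ is $\mathcal F_m$-measurable and at most }\kappa^{-m}. \tag{2.4}$$

We say that a particle is *detected* at the first time $s\ge m$ at which it lies in $X_s+W$. Let $Y_s\in\mathbb N^W$ count the particles detected at time $s$ at each site of the window. The *record* $R_s$, $s\ge m$, consists of:

- the path $X_0,\dots,X_s$;
- the multiset of trajectories of the particles detected before time $s$, each taken from its detection time up to time $s$.

The record takes countably many values and is $\mathcal F_s$-measurable. It does not contain the starting points of the detected particles.

Under $P_\eta^\flat$, the record $R_m$ is deterministic, and $R_{s+1}$ is obtained from $R_s$ in two stages. First $Y_s$ is drawn from a conditional law that we call $Q_s^\eta(R_s)$. The pair $(R_s,Y_s)$ determines the content of the window. Then the walk and the detected particles each make a step, according to a kernel that does not depend on $\eta$.

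Consider a value $r$ of $R_s$, with path $(x_j)_{j\le s}$. For a single particle $Z$ started at $x$, and for $y\in W$, we define

$$g(x)=\mathrm{Prob}[Z_j\notin x_j+W\text{ for } m\le j<s],$$

$$g(x,y)=\mathrm{Prob}[Z_j\notin x_j+W\text{ for } m\le j<s,\ Z_s=x_s+y].$$

By (1.1), for large $n$ and whatever the path,

$$g(x)\ge\tfrac12,\qquad g(x,y)\le\bar Ks^{-3/2},\qquad\sum_xg(x,y)\le1. \tag{2.5}$$

Let $Q_s(r)$ be the law of independent Poisson variables with means $\rho\sum_xg(x,y)$, $y\in W$. We call a configuration *good* if it belongs to

$$\mathcal G=\Big\{\eta:\ P^\flat_\eta\big[H^2(Q^\eta_s(R_s),Q_s(R_s))>b_s\text{ for some } m\le s<n\big]\le n^{-A}\Big\}. \tag{2.6}$$

LEMMA 2.1. *One can choose $c_1(A)$ so that $\nu(\mathcal G^c)\le n^{-A}$ for all $n\ge c(A)$.*

PROOF. Fix $m\le s<n$ and a record $r$. Sort the particles into those that do and those that do not meet the windows along the deterministic path of $r$ at times $m,\dots,s-1$. Given all trajectories, the probability of $\{R_s=r\}$ depends only on the particles of the first kind. Let $U$ be the multiset of starting points of the particles not detected before time $s$. We obtain two facts.

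First, condition on $\eta_0$, on $R_s=r$ and on the identities of the detected particles. The other particles are then independent, and each is conditioned to avoid the windows. A particle started at $x\in U$ is detected at time $s$ at $x_s+y$ with probability

$$f(x,y)=g(x,y)/g(x)\le2\bar Ks^{-3/2}.$$

We call $Q^U$ the resulting law of $Y_s$.

Second, under $P^\flat$ the trajectories form a Poisson process. Hence, given $R_s=r$ alone, $U$ is a Poisson process with intensity $\rho g(\cdot)$. The mean of $\sum_{x\in U}f(x,y)$ is $\rho\sum_xg(x,y)\le\bar\rho$.

We apply Lemma A.1 with $h=(2A+3)\log n$. If $c_1(A)$ is large enough, the event $B_s=\{H^2(Q^U,Q_s(R_s))>b_s/2\}$ satisfies

$$P^\flat[B_s]\le2|W|\,n^{-2A-3}.$$

Now $Q_s^{\eta_0}(R_s)$ is the conditional expectation of $Q^U$ given $(\eta_0,R_s)$. By convexity,

$$H^2(Q_s^{\eta_0}(R_s),Q_s(R_s))\le b_s/2+P^\flat[B_s\mid\eta_0,R_s].$$

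Since $b_s\ge n^{-3/2}$, Markov's inequality shows that the left-hand side exceeds $b_s$ with $P^\flat$-probability at most $cn^{-2A-3/2}$. Summing over $s$, we find that the probability in (2.6) has $\nu$-mean at most $n^{-2A}$. One more use of Markov's inequality concludes the proof. $\square$

The next proposition shows that two good configurations produce the same record with a probability that is not too small, and that a long common record is likely to remain common.

PROPOSITION 2.2. *Let $n\ge c(A)$, $m\le k\le n$ and $\eta,\eta'\in\mathcal G$. Set*

$$\zeta(r)=\min(P^\flat_\eta[R_k=r],P^\flat_{\eta'}[R_k=r]),\qquad|\zeta|=\sum_r\zeta(r).$$

*Then $|\zeta|\ge e^{-7m}$. Moreover, for every function $\Phi$ of $R_n$ with values in $[0,1]$,*

$$\sum_r\zeta(r)\,\big|E^\flat_\eta[\Phi\mid R_k=r]-E^\flat_{\eta'}[\Phi\mid R_k=r]\big|\le|\zeta|\,\varepsilon_k, \tag{2.7}$$

*where $\varepsilon_k=c(A)(\log n)^{1/2}k^{-1/4}$.*

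PROOF. We define a modified law $\tilde P_\eta$ of $R_n$. It is generated as above, except that $Q_s(r)$ replaces $Q_s^\eta(r)$ whenever the latter is undefined or $H^2(Q_s^\eta(r),Q_s(r))>b_s$. Couple the two records until the first replacement. By (2.6), the laws of $R_n$ under $P^\flat_\eta$ and $\tilde P_\eta$ are within $n^{-A}$ in total variation. The same holds for $\eta'$.

By the triangle inequality, the kernels of $\tilde P_\eta$ and $\tilde P_{\eta'}$ at time $s$ satisfy $H^2\le4b_s$ for every record. Let $m\le i\le j\le n$. Summing successively over the last transition, we see that the two laws of $R_j$ started from a common value of $R_i$ satisfy

$$1-H^2\ge\prod_{i\le s<j}(1-4b_s). \tag{2.8}$$

For $(i,j)=(m,k)$, the product is at least $e^{-3m}$, by (2.3). It follows from (2.1) that

$$|\zeta|\ge\tfrac12e^{-6m}-2n^{-A}\ge e^{-7m},$$

where we used $m=o(\log n)$.

For $(i,j)=(k,n)$, (2.1) and (2.8) bound the total variation distance between the two modified conditional laws by

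$$\Big(8\sum_{s\ge k}b_s\Big)^{1/2}\le c(A)(\log n)^{1/2}k^{-1/4}.$$

It remains to return to the original laws. We have

$$\sum_rP^\flat_\eta[R_k=r]\,\big|E_\eta^\flat[\Phi\mid R_k=r]-\tilde E_\eta[\Phi\mid R_k=r]\big|\le2n^{-A},$$

and likewise for $\eta'$. Since $4n^{-A}\le|\zeta|\,n^{-1/4}$ for large $n$, (2.7) follows. $\square$

We record for later use that

$$\theta_n\overset{\rm def}=(\kappa e^{-7})^m\ge\exp\{-c(A)(\log n)^{2/3}\}. \tag{2.9}$$

It is convenient to ignore factors that grow more slowly than any power of $n$, and we adapt a notation from random matrix theory. Consider random variables $G$ and positive numbers $y$ indexed by $n\ge2$, by a starting time $t\ge0$, and possibly by other integers in $[0,n]$. We write $G\prec y$ if, for all $p,D\ge1$ and $\varepsilon>0$,

$$\|G\|_p\le c(p,D,\varepsilon)\,n^\varepsilon y\qquad\text{whenever } t\le n^D, \tag{2.10}$$

uniformly in the other indices. Such bounds can be added and multiplied. They are preserved by conditional expectations and by maxima over polynomially many indices.

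We call $X_j-X_{j-1}$ the $j$th step. For $1\le\ell\le n$, let $\Delta_{\ell,n}(\eta)$ be the total variation distance between the laws of the steps $\ell+1,\dots,n$ under $P_\eta$ and under $P$.

PROPOSITION 2.3. *We have $\Delta_{\ell,n}(\omega_t)\prec\ell^{-1/4}$.*

PROOF. Fix $p$ and $D$. We choose $A$ at the end of the proof, and we may assume that $n$ is large. Set $J=\lceil\theta_n^{-1}\log n\rceil$ and $k=\lfloor\ell/J\rfloor$. Both $J$ and $m$ are $n^{o(1)}$, so the claim is trivial if $k<m$. Assume that $k\ge m$.

Let $\Phi$ be a function of $n-Jk$ consecutive steps, with values in $[0,1]$. For $0\le j\le J$, let $\Phi_j$ be its value on the steps that follow time $jk$, and put

$$\Psi_j(\eta)=E_\eta[\Phi_j],\qquad e_j(\eta)=P_\eta[\omega_{ik}\notin\mathcal G\text{ for some }0\le i<j].$$

We claim that for all $\eta,\eta'$,

$$\Psi_j(\eta)-\Psi_j(\eta')\le(1-\theta_n)^j+\varepsilon_k+e_j(\eta)+e_j(\eta'). \tag{2.11}$$

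This is clear for $j=0$. Suppose that it holds for some $j<J$. In proving it for $j+1$ we may take $\eta,\eta'\in\mathcal G$, since otherwise the right-hand side is at least $1$.

With $\zeta$ as in Proposition 2.2, define

$$\chi=\kappa^mw_\eta\,\frac{\zeta(r)}{P_\eta^\flat[R_k=r]}\bigg|_{r=R_k},$$

with the convention $0/0=0$. Define $\chi'$ in the same way from $\eta'$. By (2.4), these weights are $\mathcal F_k$-measurable and lie in $[0,1]$. They have the same mean,

$$E_\eta[\chi]=E_{\eta'}[\chi']=\kappa^m|\zeta|\overset{\rm def}=\theta\ge\theta_n.$$

By (2.7), $E_\eta[\chi\Phi_{j+1}]-E_{\eta'}[\chi'\Phi_{j+1}]\le\theta\varepsilon_k$. For the complementary weights, the Markov property gives

$$E_\eta[(1-\chi)\Phi_{j+1}]=E_\eta[(1-\chi)\Psi_j(\omega_k)],$$

and similarly for $\eta'$. The two weighted laws of $\omega_k$ have the same mass $1-\theta$. We integrate (2.11) against their product and divide by $1-\theta$. Adding the two contributions, we get

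$$\Psi_{j+1}(\eta)-\Psi_{j+1}(\eta')\le\theta\varepsilon_k+(1-\theta)\big((1-\theta_n)^j+\varepsilon_k\big)+E_\eta[e_j(\omega_k)]+E_{\eta'}[e_j(\omega_k)].$$

The last two terms equal $e_{j+1}(\eta)$ and $e_{j+1}(\eta')$. This proves (2.11).

We take $j=J$ and integrate over $\eta'$. Since $Jk\le\ell$,

$$\Delta_{\ell,n}(\eta)\le n^{-1}+\varepsilon_k+e_J(\eta)+\textstyle\int e_J\,d\nu.$$

By (1.4) and Lemma 2.1, $E[e_J(\omega_t)]\le cJ\,n^{dD-A}$ for all $t\le n^D$. We choose $A=dD+p+1$. The last two terms then have $L^p$ norm $O(1/n)$ when evaluated at $\omega_t$. Finally, $\varepsilon_k\le n^{o(1)}\ell^{-1/4}$. $\square$

COROLLARY 2.4. *Let $G$ be a function of the steps $\ell+1,\dots,n$, and let $G_t$ be its value on the steps $t+\ell+1,\dots,t+n$. If $G_t\prec y$, with $y$ independent of $t$, then*

$$E[G_t\mid\mathcal F_t]-E[G_0]\prec y\,\ell^{-1/4}. \tag{2.12}$$

PROOF. With $L=n^\varepsilon y$, the absolute value of the left-hand side is at most

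$$2L\,\Delta_{\ell,n}(\omega_t)+E[|G_t|1_{\{|G_t|>L\}}\mid\mathcal F_t]+E[|G_0|1_{\{|G_0|>L\}}].$$

Using sufficiently high moments of $G_t$, we see that the last two terms have $L^p$ norm $O(y/n)$. The first term is controlled by Proposition 2.3. $\square$

**3. An effective criterion.** A polynomial loss of memory with a small exponent does not by itself imply diffusive behavior. What helps here is that the error in (2.12) is proportional to the size of the fluctuations. A bound on the fluctuations therefore yields a smaller bound on the conditional drift, and this improves the bound on the fluctuations at a larger scale.

Fix a unit vector $u$ and set

$$S_{t,j}=u\cdot(X_{t+j}-X_t),\qquad\mu_j=E[S_{0,j}],\qquad V_j=\mathrm{Var}(S_{0,j}).$$

For $a\in[0,1]$, we say that condition $(F)_a$ holds if

$$S_{t,j}-\mu_j\prec n^a\qquad(0\le j\le n). \tag{3.1}$$

Condition $(F)_1$ holds because the steps are bounded. Because of the factor $n^\varepsilon$ in (2.10), the set of $a$ for which $(F)_a$ holds is closed.

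LEMMA 3.1. *Assume $(F)_a$ with $a>0$, and let $\delta=\min(a/2,1/8)$. Then, for $0\le j\le n$,*

$$E[S_{t,j}-\mu_j\mid\mathcal F_t]\prec n^{a-\delta}, \tag{3.2}$$

$$E[(S_{t,j}-\mu_j)^2\mid\mathcal F_t]-V_j\prec n^{2a-\delta}. \tag{3.3}$$

*If moreover $a\le1/2$, the limits $\mu=\lim\mu_j/j$ and $\sigma^2=\lim V_j/j$ exist, and for every $\varepsilon>0$,*

$$|\mu_j-j\mu|\le c(\varepsilon)j^{a-\delta+\varepsilon},\qquad|V_j-j\sigma^2|\le c(\varepsilon)j^{2a-\delta+\varepsilon}. \tag{3.4}$$

PROOF. Let $\ell=\min(j,\lceil\sqrt n\rceil)$ and write $S_{t,j}-\mu_j=S_t'+S_t''$, where $S_t'=S_{t,\ell}-\mu_\ell$. Applying $(F)_a$ on the scales $\lceil\sqrt n\rceil$ and $n$, we get

$$S_t'\prec n^{a/2},\qquad S_t''\prec n^a.$$

Either $S''_t=0$, or $\ell\ge\sqrt n$ and $S''_t$ depends only on the steps $t+\ell+1,\dots,t+j$. Corollary 2.4 therefore gives

$$E[(S_t'')^i\mid\mathcal F_t]-E[(S_0'')^i]\prec n^{ia-1/8}\qquad\text{for } i=1,2.$$

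As $E[S_0'']=0$, this implies (3.2). As $(S'_t+S''_t)^2-(S''_t)^2\prec n^{3a/2}$, it also implies (3.3).

Now let $i,j\ge1$ and $n=i+j$. By (3.2),

$$e\overset{\rm def}=\mu_{i+j}-\mu_i-\mu_j=E[S_{i,j}-\mu_j]=O(n^{a-\delta+\varepsilon}).$$

Furthermore,

$$V_{i+j}=V_i+E[(S_{i,j}-\mu_j)^2]+2E\big[(S_{0,i}-\mu_i)\,E[S_{i,j}-\mu_j\mid\mathcal F_i]\big]-e^2.$$

By (3.1)–(3.3), this equals $V_i+V_j+O(n^{2a-\delta+\varepsilon})$. When $a\le1/2$ and $\varepsilon$ is small, both exponents lie in $(0,1)$, and Lemma A.2 yields (3.4). $\square$

We come to the induction step.

PROPOSITION 3.2. *Condition $(F)_{1/2}$ holds. If $\sigma^2=0$, then $(F)_0$ holds.*

PROOF. Assume $(F)_a$ with $a>0$, let $\delta$ be as in Lemma 3.1, and set $k=\lceil n^{1/(1+\delta/2)}\rceil$. For $j\le n$, we cut $[t,t+j]$ into $K\le2k^{\delta/2}$ consecutive intervals $[t_i,t_i+j_i]$ with $j_i\le k$. Define the martingale differences

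$$d_i=S_{t_i,j_i}-E[S_{t_i,j_i}\mid\mathcal F_{t_i}].$$

The times $t_i$ are polynomially bounded in $k$, so we can apply (3.1) and (3.2) on scale $k$. They give $d_i\prec k^a$ and

$$S_{t,j}-\sum_i\mu_{j_i}-\sum_id_i\prec k^{a-\delta/2}.$$

Taking expectations at $t=0$ shows that $\mu_j-\sum_i\mu_{j_i}$ satisfies the same bound. Hence

$$S_{t,j}-\mu_j-\sum_id_i\prec k^{a-\delta/2}. \tag{3.5}$$

By Burkholder's inequality [8], for $p\ge2$,

$$\Big\|\sum_id_i\Big\|_p\le c(p)K^{1/2}\max_i\|d_i\|_p.$$

Thus $(F)_a$ implies $(F)_{a'}$ with $a'=(a+\delta/4)/(1+\delta/2)$. For $a\ge1/2$ we have $\delta=1/8$, so that

$$a'-\tfrac12=\tfrac{16}{17}\big(a-\tfrac12\big).$$

Starting from $a=1$ and iterating, we obtain $(F)_{1/2}$. For each $\varepsilon$ in (2.10), only finitely many iterations are needed, so the constants obey our convention.

Suppose now that $\sigma^2=0$. Let $a\le1/2$ be the smallest exponent for which $(F)_a$ holds, and assume that $a>0$. In this part of the argument, constants may depend on the whole model. By (3.3) and (3.4), $E[d_i^2\mid\mathcal F_{t_i}]\prec k^{2a-\delta}$. Rosenthal's inequality for martingales [8] states that, for $p\ge2$,

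$$\Big\|\sum_id_i\Big\|_p\le c(p)\Big\|\sum_iE[d_i^2\mid\mathcal F_{t_i}]\Big\|_{p/2}^{1/2}+c(p)K^{1/p}\max_i\|d_i\|_p.$$

The left-hand side increases with $p$, and $p$ can be taken arbitrarily large. Therefore $\sum_id_i\prec k^a$. By (3.5), condition $(F)_{a/(1+\delta/2)}$ holds, which contradicts the choice of $a$. $\square$

We can now prove the first main result.

THEOREM 3.3. *Assume (1.1) and (1.3). There are $v\in\mathbb R^d$ and a constant $c_2$ such that, for all $n,p\ge1$ and $\varepsilon>0$,*

$$|E[X_n]-nv|\le c_2n^{2/5},\qquad\|X_n-nv\|_p\le c(p,\varepsilon)\,n^{1/2+\varepsilon}. \tag{3.6}$$

*We have $X_n/n\to v$, $P$-a.s., and $v$ is a continuous function of $\rho$. For every unit vector $u$, the following are equivalent:*

(i) *there is an $n\ge1$ with $u\cdot E[X_n]>c_2n^{2/5}$;*

(ii) *$u\cdot v>0$.*

PROOF. We apply Proposition 3.2 and (3.4) in each coordinate direction, with $a=1/2$ and $\delta=1/8$. This gives (3.6), since $3/8<2/5$. The law of large numbers follows from the second bound in (3.6) and the Borel–Cantelli lemma. The first bound shows that (i) and (ii) are equivalent.

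For fixed $n$, the law of $X_n$ depends only on the trajectories that visit a finite space-time box. These form a Poisson process whose intensity is finite and proportional to $\rho$. Hence $E[X_n]$ is continuous in $\rho$. By (3.6), $E[X_n]/n$ converges to $v$ uniformly for $\rho\le\bar\rho$, so $v$ is continuous as well. $\square$

**4. The invariance principle.**

4.1. *Main result and convergence.* The variance $V_j$ is a quadratic form in $u$. By (3.4), there is therefore a nonnegative symmetric matrix $\Sigma$ such that $\sigma^2=u\cdot\Sigma u$ for every unit vector $u$.

THEOREM 4.1. *Assume (1.1) and (1.3). For $\nu$-almost every $\eta$, the processes $n^{-1/2}(X_{\lfloor nt\rfloor}-ntv)$, $t\ge0$, converge in law under $P_\eta$, in the Skorokhod topology, to a centered Brownian motion with covariance matrix $\Sigma$. The same holds under $P$. Moreover, $u\cdot\Sigma u>0$ whenever $z\mapsto u\cdot z$ is not constant on $\mathcal S_0$.*

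PROOF OF THE CONVERGENCE. Let $k=\lceil n^{16/17}\rceil$ and

$$d_i=X_{ik}-E[X_{ik}\mid\mathcal F_{(i-1)k}].$$

Since $\eta_0$ is $\mathcal F_0$-measurable, these are martingale differences under $P_\eta$ for almost every $\eta$. Fix an integer $T$. At most $cTn^{1/17}$ blocks are needed to cover $[0,Tn]$. We use Lemma 3.1 on scale $k$, with $a=1/2$ and $\delta=1/8$, and obtain three estimates.

By (3.1), (3.2) and (3.4),

$$\max_{j\le Tn}\Big|X_j-jv-\sum_{i\le j/k}d_i\Big|\prec n^{1/17}k^{3/8}+k^{1/2}\le cn^{8/17}.$$

By (3.2)–(3.4) and polarization,

$$\max_{j\le Tn}\Big|\sum_{i\le j/k}E[d_id_i^{\top}\mid\mathcal F_{(i-1)k}]-j\Sigma\Big|\prec n^{1/17}k^{7/8}+k\le cn^{16/17}.$$

By (3.1),

$$\sum_{i\le Tn/k}E[|d_i|^4\mid\mathcal F_{(i-1)k}]\prec n^{33/17}.$$

Divide the three left-hand sides by $\sqrt n$, $n$ and $n^2$, respectively. By the Borel–Cantelli lemma, they then tend to $0$, $P$-a.s., and hence $P_\eta$-a.s. for almost every $\eta$.

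For such $\eta$, the martingales $n^{-1/2}\sum_{i\le nt/k}d_i$ have conditional covariances converging to $t\Sigma$, and they satisfy the conditional Lindeberg condition. By the martingale functional central limit theorem ([11], Theorem VIII.3.33), they converge to the stated Brownian motion. The first estimate transfers the convergence to $X$. Integrating over $\eta$ gives the convergence under $P$. $\square$

4.2. *Nondegeneracy.* The idea is that the walk can change one step and, with probability at least $\theta_n$, keep all its later steps. We show that this is incompatible with condition $(F)_0$.

LEMMA 4.2. *Let $z_1\in\mathcal S_0\setminus\{z_0\}$ and $z=z_1-z_0$. Let $n\ge c(A)$, and suppose that both $\eta$ and $\tau_z\eta$ belong to $\mathcal G$. Then, for every real function $G$ of the steps $2,\dots,n$,*

$$\mathrm{Var}_\eta(u\cdot X_1+G)\ge\tfrac12\theta_n(u\cdot z)^2. \tag{4.1}$$

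PROOF. By (1.3), $P_\eta$ dominates $\kappa^m$ times each of two laws carried by disjoint events. In the first, the initial $m$ steps are forced to equal $z_0$. In the second, they are forced to equal $z_1,z_0,\dots,z_0$. The steps $2,\dots,n$ are distributed as under $P_\eta^\flat$ in the first case, and as under $P^\flat_{\tau_z\eta}$ in the second.

By Proposition 2.2 with $k=n$, these two distributions dominate a common measure $\hat\zeta$ of mass at least $e^{-7m}$. For every real $x$, we get

$$E_\eta[(u\cdot X_1+G-x)^2]\ge\kappa^m\int\big[(u\cdot z_0+G-x)^2+(u\cdot z_1+G-x)^2\big]\,d\hat\zeta.$$

The integrand is at least $(u\cdot z)^2/2$. $\square$

END OF THE PROOF OF THEOREM 4.1. Suppose that $u\cdot z\neq0$ for some $z=z_1-z_0$ with $z_1\in\mathcal S_0$, and that $\sigma^2=0$. By Proposition 3.2, $(F)_0$ holds. Constants may now depend on the whole model and on $u$. Take $n=k^4$ with $k$ a large integer, and put

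$$Z_s=u\cdot X_s-\mu_s,\qquad M_s=E[Z_n\mid\mathcal F_s],\qquad\xi_s=M_s-Z_s\qquad(0\le s\le n).$$

Thus $\xi_s=E[S_{s,n-s}\mid\mathcal F_s]-E[S_{s,n-s}]$, and $\xi_s\prec1$.

Let $s'\le s-k$. Corollary 2.4, applied with starting time $s'$, shows that $E[\xi_s\mid\mathcal F_{s'}]$ differs from a constant by a term $\prec k^{-1/4}$. Since its mean is zero,

$$E[\xi_s\mid\mathcal F_{s'}]\prec k^{-1/4}. \tag{4.2}$$

Fix $t\le n-k^2$. We denote by $\bar Z,\bar M,\bar\xi$ the averages of $Z_s,M_s,\xi_s$ over $s=t+k,t+2k,\dots,t+k^2$. Expanding the square and using (4.2), we find

$$E[\bar\xi^{\,2}]\le c(\varepsilon)n^\varepsilon(k^{-1}+k^{-1/4})\le cn^{-1/20}.$$

Since $\bar Z=\bar M-\bar\xi$ and $M$ is a martingale,

$$E[\mathrm{Var}(\bar Z\mid\mathcal F_t)]\le E[(\bar Z-M_t)^2]\le2E[(M_{t+k^2}-M_t)^2]+cn^{-1/20}. \tag{4.3}$$

On the other hand, $\bar Z-Z_t$ is the sum of $u\cdot(X_{t+1}-X_t)$ and a function of the later steps. Take $A=d+1$. By (1.4) and Lemma 2.1, both $\omega_t$ and $\tau_z\omega_t$ are good with probability at least $1/2$. Lemma 4.2 then shows that the left-hand side of (4.3) is at least $\theta_n(u\cdot z)^2/4$. By (2.9), this is much larger than $n^{-1/20}$. Hence, for large $n$,

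$$E[(M_{t+k^2}-M_t)^2]\ge\theta_n(u\cdot z)^2/16.$$

We sum over $t=0,k^2,\dots,n-k^2$ and use the orthogonality of martingale increments. The result is $V_n\ge n^{1/2-o(1)}$, which contradicts $(F)_0$. $\square$

REMARK 4.1. The independence of the particles is used in an essential way only in Lemma 2.1, which we have not been able to extend to the simple exclusion process. For nearest-neighbor particles in $d=2$, the errors $b_s$ would be of order $s^{-1}\log n$. They are not summable, and the proof of Proposition 2.2 breaks down. These two cases are left open.

## APPENDIX

**A.1. A Poisson approximation.** Let $b\le2\bar K$, and let $f:\mathbb Z^d\times W\to[0,b]$ satisfy $\sum_yf(x,y)\le1$ for every $x$. Let $U$ be a Poisson process on $\mathbb Z^d$, and assume that

$$\Lambda(y)=\sum_{x\in U}f(x,y)$$

has mean $\lambda(y)\le\bar\rho$ for each $y\in W$. Given $U$, each point $x\in U$ independently selects the site $y$ with probability $f(x,y)$, and selects nothing with the remaining probability. Let $Q^U$ be the law of the vector of counts. We write $\mathrm{Poi}(\lambda)$ for the law of independent Poisson variables with means $\lambda(y)$, $y\in W$.

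LEMMA A.1. *For every $h\ge1$, with probability at least $1-2|W|e^{-h}$,*

$$H^2(Q^U,\mathrm{Poi}(\lambda))\le c\,bh.$$

PROOF. The variable $\Lambda(y)$ is a Poisson sum with jumps at most $b$ and variance at most $b\lambda(y)$. By Bernstein's inequality, outside an event of probability $2|W|e^{-h}$,

$$|\Lambda(y)-\lambda(y)|\le\sqrt{2b\lambda(y)h}+bh\qquad\text{for all }y\in W.$$

We have $|\sqrt\Lambda-\sqrt\lambda|\le\min(|\Lambda-\lambda|/\sqrt\lambda,\,|\Lambda-\lambda|^{1/2})$. We use the first bound when $\lambda(y)\ge bh$ and the second otherwise. In both cases,

$$|\sqrt{\Lambda(y)}-\sqrt{\lambda(y)}|\le3\sqrt{bh}.$$

In particular $\Lambda(y)\le ch$, and

$$H^2(\mathrm{Poi}(\Lambda),\mathrm{Poi}(\lambda))=1-\exp\Big\{-\tfrac12\sum_y\big(\sqrt{\Lambda(y)}-\sqrt{\lambda(y)}\big)^2\Big\}\le c\,bh.$$

As in Le Cam's inequality [14], the contribution of a point $x$ can be coupled with a vector of law $\mathrm{Poi}(f(x,\cdot))$ so that they differ with probability at most $(\sum_yf(x,y))^2$. By (2.1),

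$$H^2(Q^U,\mathrm{Poi}(\Lambda))\le\|Q^U-\mathrm{Poi}(\Lambda)\|\le|W|\,b\sum_y\Lambda(y)\le c\,bh.$$

The triangle inequality for $H$ concludes the proof. $\square$

**A.2. Almost additive sequences.** The following fact is classical.

LEMMA A.2. *Let $0<\beta<1$, and suppose that $|f(i+j)-f(i)-f(j)|\le C(i+j)^\beta$ for all $i,j\ge1$. Then there is a real number $f_*$ such that $|f(j)-jf_*|\le c(\beta)Cj^\beta$ for all $j\ge1$.*

PROOF. Consecutive terms of the sequence $2^{-r}f(2^rj)$, $r\ge0$, differ by at most $Cj^\beta2^{-(r+1)(1-\beta)}$. Hence this sequence has a limit $\hat f(j)$, and $|\hat f(j)-f(j)|\le c(\beta)Cj^\beta$. Apply the hypothesis to $2^ri$ and $2^rj$, divide by $2^r$ and let $r\to\infty$. This shows that $\hat f$ is additive, so that $\hat f(j)=j\hat f(1)$. $\square$
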